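# Exponential mixing for the Hodgkin–Huxley cable equation driven by one scalar noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hodgkin–Huxley partial differential equation on an axon of any length, driven at one end by a single scalar noise of any positive intensity, has a unique statistical equilibrium and approaches it exponentially fast. The input may carry any bounded periodic signal. The same holds for neurons with arbitrary dendritic trees, and for finite networks of them, when noise and synapses act at the dendritic tips. Consequently, every point has a positive firing rate and a limiting interspike distribution, both independent of the initial state.

## 1. Introduction

Höpfner, Löcherbach and Thieullen [1] studied the long-time statistics of a Hodgkin–Huxley neuron that receives a noisy periodic signal. Their neuron is a single point. The equations of Hodgkin and Huxley [2], however, describe the propagation of spikes along a fibre. Attaching an axon $[0,l]$ to the neuron of [1] gives

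$$
\begin{aligned}
&\partial_tV=\partial_x^2V-F(V,n,m,h),\qquad \partial_xV(t,l)=0,\\
&\partial_t j=\alpha_j(V)(1-j)-\beta_j(V)j,\qquad j\in\{n,m,h\},\\
&dV(t,0)=\big[\kappa_0\,\partial_xV-F(V,n,m,h)\big](t,0)\,dt+d\xi,\\
&d\xi=\tau(S(t)-\xi)\,dt+\sigma\,dW .
\end{aligned}\tag{1}
$$

Here $F=36n^4(V+12)+120m^3h(V-120)+0.3(V-10.6)$, and $\alpha_j,\beta_j$ are the classical rates listed in [1]. One Brownian motion, acting at one point, drives four fields, three of which do not diffuse. We prove exponential mixing of (1) for all $l,\kappa_0,\tau,\sigma>0$.

**Previous results.** For the point neuron with an analytic signal, [1] shows that there are finitely many ergodic measures. The sequel [3] proves uniqueness, positive Harris recurrence and convergence of the empirical interspike distribution. Holbach [4] treats a wider finite-dimensional class.

For spatially extended stochastic neurons, well-posedness is known [5, 6]. The ergodic results I know concern passive cables [7] or FitzHugh–Nagumo systems under dissipativity assumptions, such as [8].

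For other equations with degenerate noise, mixing is known for forcing of a few Fourier modes [9, 10, 11] and for bounded boundary noise [12]. It is also known for Burgers' equation with two localized noises [13]. Liu, Xiang and Zhang [14] recently treated the Allen–Cahn equation with white noise in sufficiently many modes of a subinterval, and suggested boundary noise as an extension. They then treated Navier–Stokes with localized noise [15]. Liu and Lu [16] give a spectral gap criterion for non-smoothing equations, assuming that the Malliavin derivative has dense range.

**What is new.** To my knowledge, uniqueness of the invariant measure was not known for the Hodgkin–Huxley cable with finitely many noise sources. We prove a spectral gap with one source, and extend it to trees and networks. No analyticity, Hörmander condition, dense range or numerical computation is used. There are two main ingredients.

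1. *Stabilization along every trajectory* (Section 4). The gates act as a memory term, which obstructs null controllability from a fixed region; see [17]. A Carleman weight that is monotone in time tolerates memory and gives exponential stabilization. Although the gating rates grow exponentially in $V$, the cost is only $\exp(CN^{5/3})$, where $N$ has Gaussian tails.
2. *Reset* (Section 5). A strong, slowly alternating current saturates the gates everywhere and makes trajectories converge to one another. Thus we need no information on the unforced dynamics.

## 2. Setting and results

Let $\Gamma$ be a finite disjoint union of finite metric trees, one for each neuron. A tree may be a single point. Let $\mathcal I$ be a set of vertices of degree at most one, the *input sites*.

**(H1)** Every tree contains an input site, and at most one leaf of each tree is not an input site.

The exceptional leaf is the axon terminal.

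Give each edge a weight $\nu_e>0$ and each input site a mass $\nu_i>0$. Put $\nu=\sum_e\nu_e\,dx+\sum_i\nu_i\delta_i$. Let $H^1$ denote the continuous, edgewise $H^1$ functions. Let $\Delta$ be the nonpositive operator on $L^2(\nu)$ associated with the form $\sum_e\nu_e\int_e|u_x|^2$ on $H^1$.

The domain of $\Delta$ consists of the continuous, edgewise $H^2$ functions that satisfy Kirchhoff's condition $\sum_e\nu_e\partial_eu=0$ at vertices outside $\mathcal I$. Here $\partial_e$ is the derivative into the edge $e$. We have $\Delta u=u_{xx}$ on edges and $\Delta u(i)=(\nu_e/\nu_i)\partial_eu(i)$ at an input site, with $\Delta u(i)=0$ if $i$ is isolated. Unequal diffusivities can be absorbed into the edge lengths.

Let $\mathbf 1_i$ be the indicator of the point $i$. We consider

$$
\begin{aligned}
dV&=\big(\Delta V-G(x,y)V+H(x,y)\big)dt+\sum_{i\in\mathcal I}\mathbf 1_i\,(a_i\xi_i\,dt+b_i\,d\xi_i),\\
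\partial_ty_j&=\lambda_j(V\circ\pi_j)\big(\phi_j(V\circ\pi_j)-y_j\big),\qquad 1\le j\le J,\\
d\xi_i&=\tau_i(S_i(t)-\xi_i)\,dt+\sigma_i\,dW_i .
\end{aligned}\tag{2}
$$

The $W_i$ are independent Brownian motions, and the $S_i$ are bounded, measurable and $T$-periodic. We assume $\tau_i,\sigma_i>0$, $a_i,b_i\ge0$ and $a_i+b_i>0$. The choice $(a,b)=(0,1)$ is the input of [1]. The choice $(\tau,1)$ is a signal plus white noise, and $(1,0)$ is an Ornstein–Uhlenbeck current.

**(H2)** $G$ and $H$ are measurable in $x$ and $C^2$ in $y$ near $[0,1]^J$. They are bounded together with these derivatives, and $0<g\le G\le g_1$. Each gate is either *intrinsic* ($\pi_j$ is the identity of $\Gamma$) or *synaptic* ($\pi_j$ is constant, its value being the presynaptic point). For $x\notin\mathcal I$, $G$ and $H$ do not depend on the synaptic gates.

**(H3)** $\lambda_j,\phi_j\in C^2(\mathbb R)$, $\inf\lambda_j>0$, $|\lambda_j'|\le C\lambda_j$ and $0\le\phi_j\le1$. For some constants $\phi_j^\pm$,
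$$|v|\big(|\phi_j(v)-\phi_j^\pm|+|\phi_j'(v)|\big)\to0\qquad(v\to\pm\infty).$$

System (1) satisfies these hypotheses, with $G=36n^4+120m^3h+0.3$, $\lambda=\alpha+\beta$ and $\phi=\alpha/\lambda$. Indeed, the six classical rates have bounded logarithmic derivatives, and each $\alpha+\beta$ is bounded away from zero. At each of $\pm\infty$, either $\alpha/\beta$ or $\beta/\alpha$ decays exponentially. Finally, $\phi'=\phi(1-\phi)(\alpha'/\alpha-\beta'/\beta)$.

The state is $X=(V,y,\xi)\in\mathcal X=C(\Gamma)\times C(\Gamma;[0,1]^J)\times\mathbb R^{\mathcal I}$. We write $\|\cdot\|$ for the maximum of the supremum norms of the components, and $P_{s,t}$ for the transition operators. Put $U(X)=\exp(\|X\|^{7/4})$ and
$$
\|f\|_0=\sup\frac{|f|}{U},\qquad L(f)=\sup_{X\ne X'}\frac{|f(X)-f(X')|}{\|X-X'\|\max(U(X),U(X'))}.
$$

**Theorem 1.** *Assume (H1)–(H3). There is a unique probability measure $\mu$ on $\mathcal X$ with $\mu P_{0,T}=\mu$. The $T$-periodic family $\mu_t=\mu P_{0,t}$ satisfies $\sup_t\mu_t(U)<\infty$. There are $C,c,t_1>0$ such that*
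$$
\|P_{0,t}f-\mu_t(f)\|_0+L(P_{0,t}f)\le Ce^{-ct}\big(\|f\|_0+L(f)\big),\qquad t\ge t_1. \tag{3}
$$
*Moreover, for all $X\in\mathcal X$ and $t\ge0$, the Wasserstein distance satisfies*
$$
\mathcal W_1\big(P_{0,t}(X,\cdot),\mu_t\big)\le C(1+\|X\|)e^{-ct}. \tag{4}
$$

Fix $x_0\in\Gamma$ and thresholds $v_-<v_+$. Call $t$ a *spike time* if $V(t,x_0)=v_+$ and, for some $t'<t$, we have $V(t',x_0)\le v_-$ and $V(\cdot,x_0)<v_+$ on $[t',t)$.

**Theorem 2.** *Assume (H1)–(H3) and fix $x_0$. For all $v_-<v_+$ outside a countable set of levels, there are a number $\mathsf r\in(0,\infty)$ and a probability measure $\Pi$ with the following property. For every initial state, almost surely, the number of spikes in $[0,t]$ divided by $t$ tends to $\mathsf r$, and the empirical law of the interspike intervals converges weakly to $\Pi$.*

The Harris recurrence of [1, 3] is false for (1), and total variation cannot replace $\mathcal W_1$ (Remark 5). I do not know whether several noise-free leaves can be allowed on one tree.

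## 3. Pathwise estimates

The semigroup $e^{t\Delta}$ is positive and preserves constants. The propagator of $\partial_t-\Delta+G$ therefore lies between $e^{t(\Delta-g_1)}$ and $e^{t(\Delta-g)}$. We call this the maximum principle. We also use the spectral theorem and the inequality
$$\|u\|^2\le C\|u\|_{L^2}\|u\|_{H^1}.\tag{5}$$
Equations are understood after testing against eigenfunctions of $\Delta$, or equivalently in Duhamel form.

Let $[Q]_{\alpha,t}$ be the $\alpha$-Hölder seminorm of a path over pairs of times in $[0,t]$ at distance at most one. For a *charge path* $Q=(Q_i)$ with $Q(0)=0$, let $Z^Q$ solve
$$dZ=(\Delta-g)Z\,dt+\sum_i\mathbf 1_i\,dQ_i,\qquad Z(0)=0.$$

**Lemma 3.** *For $0<\alpha<1$, we have $\sup_{r\le t}\|Z^Q(r)\|+[Z^Q]_{\alpha,t}\le C_\alpha[Q]_{\alpha,t}$, uniformly in $t$.*

*Proof.* It suffices to treat one site $i$. For $r\le1$, let $\chi=(1-\operatorname{dist}(\cdot,i)/\sqrt r)_+$. Then $\|\chi\|_{H^1}\le Cr^{-1/4}$ and $\|\mathbf 1_i-\chi\|_{L^2}\le Cr^{1/4}$. Hence, for $n\ge1$, the function $\Delta^ne^{r\Delta}\mathbf 1_i$ is $O(r^{1/4-n})$ in $L^2$ and $O(r^{-1/4-n})$ in $H^1$. By (5), $k(r)=e^{r(\Delta-g)}\mathbf 1_i$ satisfies, for all $r>0$,
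$$\|k^{(n)}(r)\|\le Cr^{-n}e^{-gr/2}\quad(n=0,1,2),\qquad \|k'(r)\|_{H^1}\le Cr^{-5/4}e^{-gr/2}.\tag{6}$$

Extend $Q$ by zero to negative times. Integration by parts gives
$$Z^Q(t)=\int_0^\infty k'(r)\big(Q(t-r)-Q(t)\big)\,dr,$$
which proves the supremum bound. For $\delta\le1$, split this integral at $r=\delta$, and split the one for $Z^Q(t+\delta)$ at $r=2\delta$. The inner parts are $O([Q]\delta^\alpha)$. The outer parts differ by
$$\int_\delta^\infty\big(k'(r+\delta)-k'(r)\big)\big(Q(t-r)-Q(t)\big)dr+k(2\delta)\big(Q(t+\delta)-Q(t)\big),$$
which is also $O([Q]\delta^\alpha)$. ∎

Write $[\omega]_t=[\omega]_{1/3,t}$. Let $\Omega_t$ be the closure, in this norm, of the smooth paths starting at zero. It is a separable Banach space on which Wiener measure has full support. Fernique's theorem, applied on each interval $[n,n+2]$, gives for every $C$
$$\mathbb E\exp\big(C[\omega]_t^{7/4}\big)\le C'(1+t).\tag{7}$$

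Let $X_t=\Phi_t(X,\omega)$ be the solution of (2) with initial state $X$ and $W=\omega$. Put
$$N=1+\|X\|+[\omega]_t,\qquad \rho=\tfrac12\min_j\inf\lambda_j .$$
The linearization of (2) in a direction $\zeta=(u_0,w_0,\eta_0)$ for $X$ and $h$ for $\omega$ is
$$
du=\Big(\Delta u-Gu+\sum_jd_jw_j\Big)dt+\sum_i\mathbf 1_i\,dQ_i,\qquad
\partial_tw_j=-\ell_jw_j+c_j\,u\circ\pi_j,\tag{8}
$$
$$
\dot\eta_i=-\tau_i\eta_i+\sigma_i\dot h_i,\qquad \dot Q_i=a_i\eta_i+b_i\dot\eta_i .\tag{9}
$$
Here $d_j=\partial_{y_j}H-V\partial_{y_j}G$, $\ell_j=\lambda_j$ and $c_j=\lambda_j'(\phi_j-y_j)+\lambda_j\phi_j'$, with the kinetic functions evaluated at $V\circ\pi_j$. Thus
$$|d_j|\le C(1+\|V\|),\qquad \ell_j\ge2\rho,\qquad |c_j|\le C\ell_j\big(|\phi_j-y_j|+|\phi_j'|\big)\le C\ell_j.\tag{10}$$

**Lemma 4.** *System (2) has a unique global solution. The map $\Phi_t$ is $C^1$, and $D\Phi_t$ is bounded and Lipschitz on bounded subsets of $\mathcal X\times\Omega_t$. With $C,\kappa>0$ independent of $t$:*

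*(a) $\|X_t\|\le Ce^{-\kappa t}\|X\|+C(1+[\omega]_t)$.*

*(b) $\|V(r)-V(r')\|\le CN|r-r'|^{1/3}$ for $r,r'\in[1,t]$.*

*(c) For $Q=0$, the propagator of (8) from $r'$ to $r$ has norm at most $C\exp\big(C\int_{r'}^r(1+\|V\|)\big)$. Also $\|D_X\Phi_t\|\le Ce^{CNt}$.*

*Proof.* Write $\xi_i=e^{-\tau_it}\xi_i(0)+\xi_i^1$. The supremum and the Hölder seminorm of $\xi^1$ are at most $C(1+[\omega]_t)$. So is the Hölder seminorm of its charge $Q=a\int\xi^1+b\xi^1$. The function $\tilde V=V-Z^Q$ solves
$$\partial_t\tilde V=\Delta\tilde V-G\tilde V+H-(G-g)Z^Q+\sum_i\mathbf 1_i(a_i-b_i\tau_i)e^{-\tau_it}\xi_i(0).$$

The nonlinearities are $C^1$ in the supremum norm, with derivatives that are Lipschitz on bounded sets, and $Z^Q$ is affine and continuous in $\omega$. Picard iteration therefore gives local existence, uniqueness and $C^1$ dependence. The gates remain in $[0,1]$. The maximum principle gives (a), and hence global existence. Gronwall's inequality gives the assertions about $D\Phi_t$ on bounded sets.

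For (b), note that $\partial_t\tilde V-\Delta\tilde V$ is bounded by $CN$. Apply Duhamel's formula from one time unit earlier, using
$$\|(e^{\delta\Delta}-1)e^{r\Delta}\|_{L^2\to C}\le C\delta^{1/3}r^{-7/12}\qquad(0<r\le1),$$
and add Lemma 3.

For (c), (10) gives $\|w(r)\|\le\|w(r')\|+C\sup_{[r',r]}\|u\|$. Insert this into the equation for $u$ and apply the maximum principle and Gronwall's inequality. A nonzero $\eta_0$ only adds a bounded source. ∎

By (a), there is $t_0\ge3$ such that, for $t\ge t_0$,
$$\|X_t\|\le\tfrac14\|X\|+C(1+[\omega]_t),\qquad U(X_t)\le CU(X)^{1/4}\exp\big(C[\omega]_t^{7/4}\big).\tag{11}$$

**Remark 5.** By (6) and parabolic smoothing, $\int_0^t\|V\|_{H^1}\,dr<\infty$. An intrinsic gate therefore has the form $y_j(t)=E_1y_j(0)+E_2$, with $E_1,E_2\in H^1$ and $E_1>0$. Thus $y_j(t)\in H^1$ if and only if $y_j(0)\in H^1$. For (1), this splits $\mathcal X$ into two dense absorbing Borel sets. The process is neither strong Feller nor Harris recurrent, and it cannot converge to $\mu$ in total variation from every initial state.

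## 4. Stabilization along every trajectory

**Proposition 6.** *There is $C_0$, independent of $t$, with the following property. Let $t\ge3$, $(X,\omega)\in\mathcal X\times\Omega_t$ and $\|(u_0,w_0)\|\le1$. Put $\Theta=\exp(C_0N^{5/3})$. Then there is a charge path $Q$ such that the solution of (8) satisfies*
$$\|(u,w)(t)\|\le\Theta e^{-\rho t},\qquad \sup_{[0,t]}|Q|+[Q]_{1/4,t}\le\Theta .$$

We use the Carleman method of Fursikov and Imanuvilov [18]; estimates on trees appear in [19]. We need a version that is singular only at the initial time, and we prove it in full.

### 4.1 A Carleman estimate

Ignore the one-point trees in this subsection. Root each remaining tree at its leaf outside $\mathcal I$, or at any leaf if all are input sites. Prolong the edge at every other leaf by one unit. Call the resulting forest $\tilde\Gamma$, and give it the measure $\sum\nu_e\,dx$, without atoms. Orient $x$ away from the roots.

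Define $\gamma$ edge by edge as follows. It equals $1$ at the roots, and $\gamma_x=1$ on each edge. At an interior vertex, its value on each outgoing edge is $\Lambda$ times its value on the incoming edge. The constant $\Lambda\ge1$ is chosen below. Let $\psi\ge1$ be continuous with $\psi_x=-\gamma$. For $t>1$ and a parameter $s\ge1$, put
$$\theta=1+(t-1)^{-2},\qquad \varphi=-s\theta\psi-\rho t .$$

A *test function* is a continuous function $p$ on $[1,\infty)\times\tilde\Gamma$ that is smooth on each closed edge, satisfies Kirchhoff's condition at all vertices, and vanishes near the new tips and for large $t$. It need not vanish at $t=1$.

**Lemma 7.** *For suitable $\Lambda$ and $s_0$, all $s\ge s_0$ and all test functions,*
$$s^{3/2}\|e^\varphi p\|_{L^2}\le\|e^\varphi(p_t+p_{xx})\|_{L^2}.$$

*Proof.* Put $z=e^\varphi p$ and $q=\varphi_x=s\theta\gamma$. Then
$$e^\varphi(p_t+p_{xx})=\mathcal S+\mathcal A-(\varphi_t+\varphi_{xx})z,\qquad \mathcal S=z_{xx}+q^2z,\quad\mathcal A=z_t-2qz_x .$$
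Direct calculation gives
$$\mathcal S\mathcal A=(z_xz_t-qz_x^2-q^3z^2)_x+\tfrac12(q^2z^2-z_x^2)_t+q_xz_x^2+(3q^2q_x-qq_t)z^2 .$$
Since $q_x=s\theta$ and $q_t\le0$, the last two terms sum to at least $3s^3\theta^3z^2$. The time derivative integrates to zero, because $e^\varphi$ vanishes to infinite order at $t=1$.

We now show that the vertex terms are nonnegative. At an interior vertex, label the incoming edge $0$ and the outgoing edges $e$. Write $z_0,z_e$ for the values of $z_x$ on them, and $q_0$ for the incoming value of $q$. Put $\bar\nu=\sum\nu_e$ and $E=\sum\nu_ez_e^2$. Kirchhoff's condition for $p$ reads
$$\nu_0z_0=\sum_e\nu_ez_e-(\Lambda\bar\nu-\nu_0)q_0z .$$
If $\Lambda\bar\nu\ge\nu_0$, this gives $\nu_0^2z_0^2\le2\bar\nu E+2\Lambda^2\bar\nu^2q_0^2z^2$. The vertex contributes
$$\Lambda q_0E+(\Lambda^3\bar\nu-\nu_0)q_0^3z^2-\nu_0q_0z_0^2-(\Lambda\bar\nu-\nu_0)q_0zz_t .$$
The first three terms sum to at least
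$$\Big(\Lambda-\frac{2\bar\nu}{\nu_0}\Big)q_0E+\Big(\Lambda^3\bar\nu-\nu_0-\frac{2\Lambda^2\bar\nu^2}{\nu_0}\Big)q_0^3z^2 .$$
Fix $\Lambda$ so large that this is at least $q_0^3z^2$ at every interior vertex. Since $|\theta'|\le2\theta^{3/2}$, integration by parts bounds the time integral of the fourth term by $Cs\int\theta^{3/2}z^2dt$. This is absorbed for large $s$.

At a root, $z_x=qz$. The contribution is $\nu_e(2q^3z^2-qzz_t)$, and the same argument applies. The new tips contribute nothing.

Hence $\|\mathcal S+\mathcal A\|_{L^2}^2\ge2\iint\mathcal S\mathcal A\ge6s^3\|\theta^{3/2}z\|_{L^2}^2$. As $|\varphi_t+\varphi_{xx}|\le Cs\theta^{3/2}$, the lemma follows for large $s$. ∎

Let $\mathcal H$ be the space of functions on $(1,\infty)\times\tilde\Gamma$ with norm $\|v\|_{\mathcal H}=\|e^{-\varphi}v\|_{L^2}$. For $F\in\mathcal H$, Lemma 7 shows that the functional
$$-e^\varphi(p_t+p_{xx})\longmapsto\iint Fp$$
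is well defined and has norm at most $s^{-3/2}\|F\|_{\mathcal H}$. Take its Riesz representative in the closure of its domain, and multiply by $e^\varphi$. This defines a linear operator $\mathcal R$ on $\mathcal H$ such that, for all test functions,
$$\|\mathcal R\|\le s^{-3/2},\qquad -\iint(\mathcal RF)(p_t+p_{xx})=\iint Fp.\tag{12}$$

Let $v=\mathcal RF$ and $\hat v=e^{\rho t}v$. We claim that $v_t-v_{xx}=F$ on the edges of $\Gamma$, that $v(1)=0$, and that $v$ is continuous and satisfies Kirchhoff's condition at roots and interior vertices. We also claim the following bound on $\Gamma$, with $C$ independent of $s$:
$$\|\hat v_t\|_{L^2L^2}+\|\hat v\|_{L^2H^2}+\sup_t\|\hat v\|_{H^1}\le C\|F\|_{\mathcal H}.\tag{13}$$

Indeed, $F_1=e^{\rho t}F+(1+\rho)\hat v$ has $L^2$ norm at most $C\|F\|_{\mathcal H}$. Take a smooth cutoff $\chi$ equal to one near $\Gamma$ and zero near the new tips. Test (12) with products of $\chi$, a Kirchhoff eigenfunction of $\tilde\Gamma$ and a function of time. This shows that $\chi\hat v$ is the solution, with zero initial value, of
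$$(\partial_t-\partial_x^2+1)(\chi\hat v)=\chi F_1-2(\chi_x\hat v)_x+\chi_{xx}\hat v\in L^2H^{-1}.$$
Thus $\chi\hat v\in L^2H^1$. Repeat the argument with a second cutoff supported where $\chi=1$. The source is now in $L^2L^2$, and the standard energy estimate proves the claims.

### 4.2 Proof of Proposition 6

In this proof $t$ is the final time, and $r,r'$ are running times.

**Step 1: the memory operator.** For $1\le r\le t$, put
$$\mathcal K_jv(r,x)=\int_1^r\exp\Big(-\int_{r'}^r\ell_j(\cdot,x)\Big)c_j(r',x)\,v(r',\pi_jx)\,dr'.$$
Let $j$ be intrinsic and fix $x$. Since $\theta$ decreases, $e^{\varphi(r')-\varphi(r)}\le e^{\rho(r-r')}$ for $r'<r$. By (10), the kernel of $e^{-\varphi}\mathcal K_je^{\varphi}$ is therefore bounded by
$$C\ell_j(r')\exp\Big(-\tfrac12\int_{r'}^r\ell_j\Big).$$
Its integral in $r'$ is at most $C$.

To integrate in $r$, use Lemma 4(b) and $|\lambda_j'|\le C\lambda_j$. They give $\ell_j(r)\ge c\,\ell_j(r')$ for $0\le r-r'\le N^{-3}$. This range contributes at most $C$. The remaining range contributes at most
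$$C\ell_j(r')\exp\big(-c\,\ell_j(r')N^{-3}/2\big)\le CN^3 .$$
Schur's test bounds the operator by $CN^{3/2}$.

Define $\mathcal Bv=-Gv+\sum_{j\text{ intrinsic}}d_j\mathcal K_jv$ on $(1,t)\times\Gamma$, and $\mathcal Bv=0$ elsewhere. Then
$$\|\mathcal B\|_{\mathcal H\to\mathcal H}\le CN^{5/2}.$$
Choose $s=C'N^{5/3}\ge s_0$, with $C'$ so large that $\|\mathcal R\|\,\|\mathcal B\|\le\frac12$.

**Step 2: reduction to a source term.** Let $(u^0,w^0)$ solve (8) with $Q=0$ and the given initial data. Let $\chi(r)$ be a smooth cutoff equal to $1$ for $r\le2$ and $0$ for $r\ge3$. Let $\bar w$ solve the gate equations in (8) with initial value $w_0$ and with $\chi u^0$ in place of $u$. We seek a solution of the form
$$u=\chi u^0+v,\qquad w_j=\bar w_j+\mathcal K_jv,\qquad v=0\ \text{ on }[0,1].$$
This requires
$$dv=\Big(\Delta v-Gv+\sum_jd_j\mathcal K_jv+f\Big)dr+\sum_i\mathbf 1_i\,dQ_i,\qquad f=\sum_jd_j(\bar w_j-\chi w_j^0)-\chi'u^0.\tag{14}$$

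The source $f$ vanishes for $r\le2$. Lemma 4(c) on $[0,3]$, together with $\ell_j\ge2\rho$, gives $|\bar w|+|f|\le e^{CN-2\rho r}$. Extend $f$ by zero outside $[0,t]\times\Gamma$. Since $\theta\le2$ on its support, $\|f\|_{\mathcal H}\le e^{CN+Cs}\le\exp(CN^{5/3})$.

**Step 3: the control.** Solve $F=f+\mathcal B\mathcal RF$ in $\mathcal H$ by a Neumann series, so that $\|F\|_{\mathcal H}\le2\|f\|_{\mathcal H}$. Put $v=\mathcal RF$, and put $v=0$ on one-point trees.

Synaptic gates do not enter the equation on edges, so (14) holds there. By (H1), every vertex outside $\mathcal I$ is a root or an interior vertex. Thus $v(r)$ is in the domain of $\Delta$ for almost every $r$. Equation (14) then holds at the input sites too, if we set $Q=0$ on $[0,1]$ and
$$Q_i(r)=v(r,i)-\int_1^r\Big(\Delta v-Gv+\sum_jd_j\mathcal K_jv+f\Big)(r',i)\,dr' .$$

By (13) and (5), $e^{\rho r}v$ is bounded and $\frac14$-Hölder in time with values in $C(\Gamma)$, with constants at most $\exp(CN^{5/3})$. By (10), $e^{\rho r}\mathcal K_jv$ obeys the same supremum bound for every $j$. By (13), the $L^2(dr)$ norm of $e^{\rho r}\Delta v(r,i)$ obeys this bound as well. Both assertions of the proposition follow. ∎

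### 4.3 Realizing the control by a shift of the noise

**Corollary 8.** *After enlarging $C_0$, the following holds. Given $t\ge3$ and $R,\varepsilon>0$, there is $C$ such that, whenever $\|X\|,[\omega]_t\le R$ and $\|\zeta\|\le1$:*

*(i) If $\zeta=(u_0,w_0,0)$, some $h$ with $\|\dot h\|_{L^2}\le C$ gives, in (8)–(9),*
$$\|(u,w)(t)\|\le\Theta e^{-\rho t}+\varepsilon,\qquad\|\eta(t)\|\le\Theta .$$

*(ii) If $\zeta=(0,0,\eta_0)$, some $h$ with $\|\dot h\|_{L^2}\le C$ gives*
$$\|(u,w)(t)\|\le\varepsilon,\qquad\|\eta(t)\|\le1 .$$

*Proof.* Take $Q$ from Proposition 6 in case (i), and $Q=0$ in case (ii). By Lemma 3 and Gronwall's inequality, $(u,w)(t)$ is Lipschitz in $Q$ for the norm $[\cdot]_{1/8,t}$, uniformly on the given bounded set.

Approximate $Q$ in this norm by a smooth $\tilde Q$ that starts at zero, is constant near both endpoints, and satisfies $\sup|\tilde Q|\le\sup|Q|$. A time change followed by mollification achieves this. Since $[Q]_{1/4,t}$ is bounded, the $C^2$ norm of $\tilde Q$ is bounded in terms of $t,R,\varepsilon$.

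If $b_i>0$, solve $b_i\dot\eta_i+a_i\eta_i=\tilde Q_i'$ with the prescribed initial value. Then $|\eta_i(t)|\le|\eta_i(0)|+2\sup|Q|/b_i$.

If $b_i=0$, take $\eta_i(r)=\tilde Q_i'(r)/a_i+\eta_i(0)(1-r/\delta)_+$ with $\delta$ small. Then $\eta_i(t)=0$, and the extra charge is $O(\delta^{7/8})$ in $[\cdot]_{1/8,t}$.

In both cases, define $h$ by $\sigma_i\dot h_i=\dot\eta_i+\tau_i\eta_i$. ∎

The corollary does not contract $\eta$. When $a=0$, as in [1], $\eta$ records the net injected charge. The next section supplies the missing contraction.

## 5. Reset by a strong alternating current

**Proposition 9.** *For every $R$ there are a locally Lipschitz path $\omega^*$ and constants $C,c>0$ such that, for $\|X\|\le R$ and $t\ge0$,*
$$\|\Phi_t(X,\omega^*)\|\le C,\qquad\|D_X\Phi_t(X,\omega^*)\|\le Ce^{-ct}.$$
*Given $v_-<v_+$, we can also arrange that, for all these $X$, the voltage is everywhere below $v_--1$ at one fixed time and everywhere above $v_++1$ at a later fixed time.*

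*Proof.* We first choose $M\ge R+1$ large, and then $t_*$ large. Let $\iota$ be smooth, odd and $2t_*$-periodic, with $|\iota|\le M$ and $\iota=M$ on $[1,t_*-1]$.

The solution of $b_i\dot\xi_i^*+a_i\xi_i^*=\iota$ with $\xi_i^*(0)=0$ is bounded. For $a_i=0$, this holds because $\iota$ has mean zero. Define $\omega^*$ by
$$\sigma_i\dot\omega_i^*=\dot\xi_i^*+\tau_i(\xi_i^*-S_i).$$
Then $\xi_i=\xi_i^*+e^{-\tau_it}\xi_i(0)$, and the current at site $i$ is $\iota+O(Re^{-\tau_it})$. The maximum principle gives $\|V\|\le CM$, with $C$ independent of $M$ and $t_*$.

Consider a plateau on which $\iota=\pm M$, beginning at time $r_0$. On this plateau, the maximum principle gives
$$\pm V(r)\ge M\int_0^{r-r_0}e^{r'(\Delta-g_1)}\mathbf 1_{\mathcal I}\,dr'-CMe^{-\kappa(r-r_0)}-C .$$
The integral converges uniformly to $(g_1-\Delta)^{-1}\mathbf 1_{\mathcal I}$, which is continuous and nonnegative. It is strictly positive. Otherwise a zero would propagate, by Kirchhoff's condition and uniqueness for the edge ODE, to an input site, where it would contradict the equation.

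Consequently, for large $M$ we have $\pm V\ge c_0M$ everywhere after a fixed delay, with $c_0>0$ independent of $M$ and $t_*$. This proves the last assertion.

By (H3), after a total delay $t_M$ independent of $t_*$, we also have $|y_j-\phi_j^\pm|=o(1/M)$ as $M\to\infty$. On the rest of the plateau, (10) then gives
$$|c_j|\le\ell_j\cdot o(1/M),\qquad|d_j|\le CM .$$
Put $\hat w=C'Mw$, with $C'$ so large that $|\sum_jd_jw_j|\le\frac g2\|\hat w\|$. Now fix $M$ so large that $C'M|c_j|\le\ell_j/2$.

Take $Q=0$ in (8), and let $\kappa'=\frac14\min(g,2\rho)$. Measure time from $r_0+t_M$, and put $E(r)=\sup_{0\le r'\le r}e^{\kappa'r'}\|(u,\hat w)(r')\|$. Duhamel's formula for each component gives
$$E(r)\le E(0)+\tfrac23E(r).$$
Thus the solution decays at rate $\kappa'$ until the plateau ends.

The rest of each half-period has length $t_M+2$, and Lemma 4(c) applies there. The propagator over a half-period therefore has norm at most $C_Me^{-\kappa't_*}$. Choose $t_*$ so that this is at most $\frac12$. Then (8) with $Q=0$ is uniformly exponentially stable. The component $\eta_i=e^{-\tau_it}\eta_i(0)$ adds only an exponentially decaying source, so $D_X\Phi_t$ decays exponentially. ∎

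## 6. Proof of Theorem 1

We combine a gradient estimate with a Harris argument, following Hairer and Mattingly [9, 10, 20]. Patching finitely many deterministic controls by a partition of unity also appears in [16]. We use two gradient seminorms to handle the direction $\eta$.

For $0<\beta\le1$, put $U_\beta=1+\beta U$. Define $A(f)$ like $L(f)$, but over pairs with the same $\xi$. Define $B(f)$ like $L(f)$, but over pairs with the same $(V,y)$ and with $U_\beta$ in place of $U$. Then
$$A\le L,\qquad B\le L/\beta,\qquad L\le A+2B .$$

For a direction $\zeta$ pointing into $\mathcal X$, write
$$\partial_\zeta f(X)=\limsup_{\delta\downarrow0}\frac{|f(X+\delta\zeta)-f(X)|}{\delta}.$$
Since $\mathcal X$ and $U$ are convex, the seminorms of a continuous function can be bounded by bounding these derivatives.

Let $t\ge t_0$, $\|\zeta\|=1$ and $\delta\le1$. Lemma 4(c) and (11) give
$$\big|f(\Phi_t(X+\delta\zeta,\omega))-f(\Phi_t(X,\omega))\big|\le\delta L(f)\,C_t\exp\big(C_t[\omega]_t^{7/4}\big)\,U(X)^{1/2}.\tag{15}$$
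By (7), (11) and (15), $P_{0,t}$ is bounded for both $L$ and $\|\cdot\|_0$, locally uniformly in $t\ge t_0$.

**Lemma 10.** *Fix $t\ge t_0$, $\beta$, and a set $\mathcal Z$ of unit directions. Let $r_1(X,\omega),r_2(X,\omega)\ge0$ be Lipschitz in $\omega$, uniformly on bounded sets. Suppose that for all $R,\varepsilon>0$ there is $C$ with this property: for $\|X\|,[\omega]_t\le R$ and $\zeta\in\mathcal Z$, some $h$ with $\|\dot h\|_{L^2}\le C$ gives*
$$\|(u,w)(t)\|\le r_1+\varepsilon,\qquad\|\eta(t)\|\le r_2+\varepsilon .$$
*Then for every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $X$ and all $\zeta\in\mathcal Z$ pointing into $\mathcal X$,*
$$\partial_\zeta P_{0,t}f(X)\le A(f)\,\mathbb E[r_1U(X_t)]+B(f)\,\mathbb E[r_2U_\beta(X_t)]+U(X)\big(\varepsilon L(f)+C_\varepsilon\|f\|_0\big).$$

*Proof.* For $\|X\|$ larger than some $R$, (15) already gives the bound $\varepsilon L(f)U(X)$. So let $\|X\|\le R$. By (15) and (7), there is a compact set $\Omega'\subset\Omega_t$ whose complement contributes at most $\frac\varepsilon2L(f)U(X)$ to the difference quotient.

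Apply the hypothesis, with a small error $\varepsilon'$, on a ball containing a neighbourhood of $\Omega'$. Choose finitely many Lipschitz functions $\chi_k\ge0$, supported in small balls with centres $\omega_k\in\Omega'$, such that $\sum\chi_k\le1$ with equality on $\Omega'$. Let $h_k$ be the control for $(X,\omega_k,\zeta)$.

The controls are uniformly bounded, and $D\Phi_t,r_1,r_2$ are Lipschitz in $\omega$ on bounded sets. If the balls are small enough, $h_k$ therefore works throughout $\operatorname{supp}\chi_k$ with error $2\varepsilon'$. The balls and the functions $\chi_k$ can be chosen independently of $X$ and $\zeta$.

Each $h_k$ is deterministic, so the Cameron–Martin theorem applies. The density for the shift $\delta h_k$ differs from one by $O(\delta)$ in $L^1$. Also $\chi_k(\omega+\delta h_k)-\chi_k(\omega)=O(\delta)$, and $|f\circ\Phi_t|\le C\|f\|_0$ on bounded sets. Hence
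$$\mathbb E\big[\chi_k(\omega)f(\Phi_t(X+\delta\zeta,\omega))\big]=\mathbb E\big[\chi_k(\omega)f(\Phi_t(X+\delta\zeta,\omega+\delta h_k))\big]+O(\delta\|f\|_0).$$
Subtract $\mathbb E[\chi_kf(X_t)]$, divide by $\delta$, and let $\delta\downarrow0$. By Fatou's lemma, the upper limit of the absolute value is at most
$$\mathbb E\Big[\chi_k\Big(A(f)(r_1+2\varepsilon')U(X_t)+B(f)(r_2+2\varepsilon')U_\beta(X_t)\Big)\Big]+C\|f\|_0 .$$
Sum over $k$. The terms containing $\varepsilon'$ total at most $\frac\varepsilon2L(f)U(X)$ if $\varepsilon'$ was chosen small enough. ∎

**Step 1: the voltage and gate directions.** Since $5/3<7/4$, (7) and (11) give
$$\mathbb E[\Theta\,U(X_t)]\le C(1+t)U(X),$$
with $C\ge1$ independent of $t\ge t_0$. Fix a multiple $t_1\ge t_0$ of $T$ such that $C_1=C(1+t_1)$ satisfies $C_1e^{-\rho t_1}\le\frac18$. Put $P=P_{0,t_1}$. Corollary 8(i) and Lemma 10, with $\varepsilon=\frac18$, give for every $\beta$
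$$A(Pf)\le\tfrac14A(f)+3C_1B(f)+C_\beta\|f\|_0 .\tag{16}$$
The constant $C_1$ does not depend on $\beta$.

By (11), $PU\le CU^{1/4}$. Hence there is $K\ge1$ with
$$P^nU\le\tfrac12U+K\qquad(n\ge1).\tag{17}$$
Let $\mathcal C=\{U\le8K\}$, a bounded convex set. By Proposition 9 and Lemma 4, for every $\varepsilon>0$ and all large $n$ there is a nonempty open set $\mathcal O\subset\Omega_{nt_1}$ such that
$$\sup_{X\in\mathcal C}\|D_X\Phi_{nt_1}(X,\omega)\|\cdot\sup_{X\in\mathcal C}U(\Phi_{nt_1}(X,\omega))\le\varepsilon\qquad(\omega\in\mathcal O).\tag{18}$$

**Step 2: the input directions.** Take $\varepsilon=1/(192C_1)$ in (18), and put $t=nt_1$. Let $\chi:\Omega_t\to[0,1]$ be Lipschitz, nonzero and supported in $\mathcal O$. Put $p=\mathbb E\chi>0$ and $\beta=p/(2K)$.

Let $h$ be the control from Corollary 8(ii). For $X\notin\mathcal C$, use $h$, so that $r_1=0$ and $r_2=1$. In this case $\beta U(X)\ge4p$, and (17) gives
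$$\mathbb EU_\beta(X_t)\le1+\tfrac34\beta U(X)\le(1-p/6)U_\beta(X).$$

For $X\in\mathcal C$, use $(1-\chi(\omega))h$. By linearity, we may take $r_1=\chi\|D_X\Phi_t\|$ and $r_2=1-\chi+r_1$. Here $\mathbb E[r_1U(X_t)]\le p\varepsilon$, and
$$\mathbb E[(1-\chi)U_\beta(X_t)]\le1-p+\beta\big(\tfrac12U(X)+K\big)\le(1-p/2)U_\beta(X).$$

Lemma 10, with error $p\varepsilon\beta$, now gives
$$B(P^nf)\le(1-p/6)B(f)+2p\varepsilon\big(A(f)+2B(f)\big)+C\|f\|_0 .\tag{19}$$
Put $M_k=\max\big(A(P^kf)/(6C_1),\,B(P^kf)\big)$. By (16), (17) and (19),
$$M_k\le(1-p/12)\max(M_{k-1},M_{k-n})+C\|f\|_0\qquad(k\ge n).$$
Since $M_k\le CL(f)$ for $k<n$, induction gives $C_2\ge1$ and $\vartheta<1$ with
$$L(P^kf)\le C_2\vartheta^kL(f)+C_2\|f\|_0\qquad(k\ge0).\tag{20}$$

**Step 3: the spectral gap.** We now choose $n,\mathcal O,p,\beta$ afresh. Put $\varepsilon_1=1/(192C_2)$. Apply (18) with $\varepsilon=\varepsilon_1/\operatorname{diam}\mathcal C$ and with $n$ so large that $C_2\vartheta^n\le\frac12$. Put $p=\mathbb P(\mathcal O)>0$, $\beta=p/(2K)$ and
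$$\operatorname{osc}f=\sup_{X,X'}\frac{|f(X)-f(X')|}{U_\beta(X)+U_\beta(X')}.$$
Then $\|f-f(0)\|_0\le4\operatorname{osc}f$, so (20) gives
$$L(P^nf)\le\tfrac12L(f)+4C_2\operatorname{osc}f .$$

Drive the solutions from $X$ and $X'$ with the same noise, and put $\Sigma=U(X)+U(X')$. If $\Sigma\le8K$, use (18) on $\mathcal O$ and (17) on its complement to get
$$|P^nf(X)-P^nf(X')|\le p\varepsilon_1L(f)+\big(2-p+\tfrac12\beta\Sigma\big)\operatorname{osc}f .$$
If $\Sigma>8K$, then $\beta\Sigma>4p$, and (17) bounds the same difference by $(2+\frac34\beta\Sigma)\operatorname{osc}f$. Together these give
$$\operatorname{osc}P^nf\le(1-p/6)\operatorname{osc}f+p\varepsilon_1L(f).$$

Thus $P^n$ contracts the seminorm $\max\big(\operatorname{osc}f,\,L(f)/(16C_2)\big)$ by the factor $1-p/12$. It follows that
$$L(P^kf)+\|P^kf-P^kf(0)\|_0\le Ce^{-ck}\big(L(f)+\|f\|_0\big).\tag{21}$$

**Step 4: conclusion.** Integrate (21) against $P(0,\cdot)$, for $1$-Lipschitz $f$ with $f(0)=0$. This shows that $\delta_0P^k$ is Cauchy for $\mathcal W_1$. Its limit $\mu$ is $P$-invariant because $P$ is Feller, and $\mu(U)<\infty$ by (17).

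Integrating (21) against $\mu$ lets us replace $P^kf(0)$ by $\mu(f)$. By dominated convergence, $\mu$ is then the only $P$-invariant probability measure. Since $P$ is a power of $P_{0,T}$, the measure $\mu P_{0,T}$ is $P$-invariant, and so equals $\mu$. This proves existence and uniqueness.

For $t\ge t_1$, write $P_{0,t}=P^kP_{0,r}$ with $t_1\le r<2t_1$. This gives (3) and the bound on $\mu_t(U)$.

For (4), let $f$ be $1$-Lipschitz with $f(0)=0$. Bounded $t$ is covered by Lemma 4(a). For large $t$, choose a multiple $r$ of $T$ in $[t/3,t/2]$. If $\|X\|\le e^{\kappa r}$, then $\mathbb EU(X_r)\le C(1+r)$, and we apply (3) from time $r$. Otherwise Lemma 4(a) gives
$$|P_{0,t}f(X)-\mu_t(f)|\le\mathbb E\|X_t\|+C\le C(1+t)e^{-\kappa r}\|X\| .$$
Both cases yield (4), after decreasing $c$. ∎

## 7. Proof of Theorem 2

Fix an initial state and a multiple $l$ of $t_1$. Let $\mathbf X_k=(X_{kl+r})_{0\le r\le l}$ be the successive path segments.

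**Empirical measures.** Let $\Psi$ be bounded and Lipschitz on $C([0,l];\mathcal X)$. By Lemma 4(c), the function $X\mapsto\mathbb E_X\Psi$ has finite seminorm $L$. The Markov property, (3) and (17) then give
$$\big|\mathbb E\big[(\Psi(\mathbf X_k)-\mathbb E_\mu\Psi)(\Psi(\mathbf X_{k'})-\mathbb E_\mu\Psi)\big]\big|\le Ce^{-c|k-k'|}.$$
Chebyshev's inequality and Borel–Cantelli along the squares show that the averages of $\Psi(\mathbf X_k)$ converge almost surely to $\mathbb E_\mu\Psi$. Apply this to a countable convergence-determining family. Almost surely, the empirical measure of the segments converges weakly to the law of a segment started from $\mu$.

**Spike functionals.** Let $D$ be the set of all atoms, under $\mathbb P_\mu$, of the maxima and minima of $V(\cdot,x_0)$ over intervals with endpoints in $T\mathbb Q$, including one-point intervals. This set is countable. Take $v_\pm\notin D$. Then, $\mathbb P_\mu$-almost surely, neither threshold is a local extreme value or an endpoint value of the segment. At such a segment, the number of spikes is locally constant and the spike times are continuous.

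Now let $\Psi$ be either the number of spikes or the sum of $f$ over the interspike intervals, where $f\ge0$ is bounded and continuous. Then $\Psi$ is $\mathbb P_\mu$-almost surely continuous.

Let $\Xi_k$ be the Hölder seminorm of the noise on the $k$th segment. These variables are i.i.d. and have all moments. Lemma 4(b) and (11) give, for $k\ge1$,
$$\Psi(\mathbf X_k)\le C_l\big(1+\|X_{(k-1)l}\|+\Xi_{k-1}+\Xi_k\big)^3,\qquad\|X_{kl}\|\le\tfrac14\|X_{(k-1)l}\|+C(1+\Xi_{k-1}).$$
By the strong law for the $\Xi_k^6$, the averages of $\Psi(\mathbf X_k)^2$ are almost surely bounded. This gives uniform integrability. Hence the averages of $\Psi(\mathbf X_k)$ converge almost surely to $\mathbb E_\mu\Psi(\mathbf X_0)<\infty$.

**Removing the cuts.** A segment detects all its spikes except possibly the first. So cutting $[0,nl]$ into $n$ segments decreases $\Psi$ by an amount between $0$ and $Cn$, with $C$ independent of $l$. Also, $\Psi_{[0,t]}$ is nondecreasing in $t$. The upper and lower limits of $\Psi_{[0,t]}/t$ therefore lie in
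$$\big[\,\mathbb E_\mu\Psi(\mathbf X_0)/l,\ \ (\mathbb E_\mu\Psi(\mathbf X_0)+C)/l\,\big].$$
Letting $l\to\infty$ gives a finite deterministic limit, independent of the initial state.

For the spike count, call this limit $\mathsf r$. Apply the last assertion of Proposition 9 to a ball of positive $\mu$-measure. Since Wiener measure has full support, a long segment contains a spike with positive $\mathbb P_\mu$-probability. Hence $\mathsf r>0$.

Taking ratios, the empirical mean of $f$ over the interspike intervals has a deterministic limit. The empirical laws are tight, since their means tend to $1/\mathsf r$. Using a countable determining family of functions $f$ gives almost sure weak convergence to a deterministic law $\Pi$. ∎
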